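# Global regularity of segregation fronts in reaction-(cross-)diffusion systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two segregated populations that are driven by a common pressure and grow at different rates meet along a sharp front. In more than one dimension the velocity of this front is a priori not Lipschitz, and the global theory has been confined to weak solutions. We prove that smooth fronts stay smooth for all times, in every dimension and for data of any size, also when the populations are surrounded by vacuum. More precisely, for every bounded weak solution, the $C^{k,\alpha}$ regularity of the front is conserved along particle trajectories, forwards and backwards in time. We also show that bounded variation, on which the one-dimensional theory rests, can be lost instantly in the plane.

## 1. Introduction

This paper concerns two population densities $\rho,\eta\ge0$ on a flat torus $\Omega$ of dimension $d\ge2$, governed by

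$$
\begin{cases}
\partial_t\rho=\operatorname{div}(\rho\nabla p)+\rho F_1(\rho,\eta),\\
\partial_t\eta=\operatorname{div}(\eta\nabla p)+\eta F_2(\rho,\eta),
\end{cases}
\qquad p=\chi'(\sigma),\quad \sigma=\rho+\eta .
\tag{1.1}
$$

The pressure $p$ expresses resistance to crowding, and $F_1,F_2$ are growth rates. The diffusive part goes back to Gurtin and Pipkin [21] and to Bertsch, Gurtin, Hilhorst and Peletier [5]. With reactions, (1.1) is a standard model of contact inhibition between a tumour and its host tissue [4, 6]. Its distinctive feature is segregation: $\rho$ may occupy a set $E_t$ and $\eta$ its complement. The system then becomes the free boundary problem

$$
\partial_t\sigma=\operatorname{div}(\sigma\nabla p)+\sigma\big(F_1(\sigma,0)\mathbf 1_{E_t}+F_2(0,\sigma)\mathbf 1_{\Omega\setminus E_t}\big),\qquad V=-\nabla p\cdot n\ \text{ on }\partial E_t,
\tag{1.2}
$$

where $V$ is the normal velocity of the front $\partial E_t$.

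In one dimension, Carrillo, Fagioli, Santambrogio and Schmidtchen [10] constructed solutions of bounded variation by a splitting scheme and proved segregation in the presence of vacuum. In several dimensions, weak solutions were obtained in [6] without vacuum and in [22, 30, 24] with vacuum. Jacobs [25] constructed almost everywhere defined flows and deduced segregation. Recent work has turned to species-dependent drifts, see for instance [31, 11].

These results describe $E_t$ only as a measurable set. Galiano, Shmarev and Velasco [20] derived the law of motion of the front for suitable data. For an incompressible model with unequal mobilities, Kim and Tong [26] proved local well-posedness near radial configurations. To our knowledge, it has remained open whether a smooth front in (1.2) can form a corner or a cusp in finite time.

The difficulty is that $\Delta p$ jumps across the front. The velocity $-\nabla p$ is therefore only log-Lipschitz a priori, and any better bound depends on the geometry that one is trying to control. The same circularity arises for vortex patches, where it was resolved by Chemin [12] and by Bertozzi and Constantin [2]; see [13] for local versions. Aggregation patches and related transport equations are treated in [3, 9, 8]. In those problems the velocity is the convolution of the patch with a fixed kernel. Here it comes from a nonlinear, degenerate parabolic equation, and it depends on the whole past of the front.

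Our main result, Theorem 2.5, states that inside the populated region the flow neither creates nor removes singularities of the front. If the front is $C^{k,\alpha}$ near a particle at one time, then it is $C^{k,\alpha}$ along the whole trajectory of that particle, and the trajectory never reaches the vacuum. This holds for every bounded weak solution, however rough it is elsewhere. In particular, (1.2) has global solutions with smooth fronts, without any smallness, symmetry or monotonicity assumption (Corollary 2.6). By contrast, the $BV$ estimates of [10] have no counterpart in the plane (Theorem 4.1).

The proof has three ingredients.

First, the rate of compression $w$, which is the material derivative of $\log\sigma$, is Hölder continuous across the front. It plays the role of the effective viscous flux in Hoff's work on compressible fluids [23].

Second, a logarithmic lower bound on $w$ keeps trajectories away from the vacuum. It belongs to the family of Aronson–Bénilan estimates [1] and builds on the integral versions in [22, 14, 25].

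The third and central ingredient is a pointwise estimate. We follow a single particle and compare $E_t$ with a moving half-space in a singularly weighted $L^1$ norm. Weighted volume errors are familiar from weak–strong uniqueness for interfaces [19]. Here the estimate closes because the normal component of the Newtonian field is the Poisson kernel, which is integrable over hyperplanes. The argument applies directly to a given weak solution, so it requires no uniqueness theorem for (1.1).

Section 2 fixes the setting and states the main result, which is proved in Section 3. Section 4 contains the example of loss of bounded variation.

## 2. Preliminaries and main result

Throughout, $F_1,F_2\in C^\infty([0,\infty)^2)$ and $\chi\in C^1([0,\infty))\cap C^\infty((0,\infty))$ with $\chi''>0$. The initial data $\rho_0,\eta_0\ge0$ are bounded, and $\sigma_0=\rho_0+\eta_0$. We assume one of the following:

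- **(H-i)** $\operatorname{ess\,inf}\sigma_0>0$;
- **(H-ii)** $\chi'(\sigma)=\sigma^\gamma$ for some $\gamma>0$.

Thus the pressure law is arbitrary if there is no vacuum, and vacuum is allowed for all power laws. We put $\beta(\sigma)=\int_0^\sigma s\chi''(s)\,ds$, and we set $r=\rho/\sigma$ on $\{\sigma>0\}$ and $r=0$ elsewhere.

### 2.1. Weak solutions

**Definition 2.1 (Weak solutions).** Let $T<\infty$. A weak solution on $[0,T)$ is a pair of bounded nonnegative functions $\rho,\eta$, weakly continuous in time and attaining the initial data, such that $\beta(\sigma)\in L^2(0,T;H^1(\Omega))$ and (1.1) holds in distributions. The fluxes are understood as $r\nabla\beta(\sigma)$ and $(1-r)\nabla\beta(\sigma)$.

The total density solves

$$
\partial_t\sigma=\Delta\beta(\sigma)+\sigma R,\qquad R:=rF_1+(1-r)F_2\in L^\infty .
\tag{2.1}
$$

We use the following classical facts about this scalar equation [32, 15]. It obeys the comparison principle, and its solutions depend continuously in $L^1$ on the datum and the source. Under (H-i), $\sigma$ stays bounded below. Under (H-ii), comparison with a Barenblatt profile bounds $\sigma$ below for a short time near any point around which $\sigma_0$ is bounded below. In both cases $\sigma$ is Hölder continuous on $[\tau,T)\times\Omega$ for $\tau>0$, with bounds that depend on $R$ only through $\|R\|_{L^\infty}$.

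The *populated region* is the relatively open set

$$
\mathcal O=\{(t,x):0<t<T,\ \sigma(t,x)>0\}\ \cup\ \{(0,x):\sigma_0\text{ is }C^2\text{ and positive near }x\}.
$$

Local statements in $\mathcal O$ therefore hold up to $t=0$. In $\mathcal O$ we write

$$
v=-\nabla p,\qquad D_t=\partial_t+v\cdot\nabla,\qquad a=\beta'(\sigma),\qquad w=\Delta p+R .
$$

Then (2.1) gives

$$
D_t\sigma=\sigma w,\qquad D_tp=aw,\qquad \operatorname{div}v=R-w .
\tag{2.2}
$$

The letter $m=m(t)\ge1$ denotes an integrable function of time. Like the constants $c$ and $C$, it may change from line to line.

### 2.2. Linear estimates

Let $Q_\varrho$ denote a backward parabolic cylinder of radius $\varrho\le1$. The first estimate is the standard $L^q$ theory for equations in divergence form [28].

**Lemma 2.2.** *Let $\mathfrak a$ be a uniformly continuous, bounded, uniformly elliptic matrix, and let $2\le q<\infty$. If $u,\nabla u\in L^2$ and*

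$$
\partial_tu-\operatorname{div}(\mathfrak a\nabla u)=\operatorname{div}f+g
\tag{2.3}
$$

*in $Q_{2\varrho}$, then*

$$
\|\nabla u\|_{L^q(Q_\varrho)}\le C\big(\varrho^{-1}\|u\|_{L^q(Q_{2\varrho})}+\|f\|_{L^q(Q_{2\varrho})}+\varrho\|g\|_{L^q(Q_{2\varrho})}\big).
$$

*For $q>d+2$ the right-hand side also controls the parabolic Hölder seminorm of $u$ of exponent $1-(d+2)/q$. The estimates hold up to the initial time if the $W^{1,q}$ norm of $u(0)$ is added on the right.*

Covering by cylinders of radius comparable to $\sqrt t$ gives an estimate that does not involve $u(0)$:

$$
\|t^{1/2}\nabla u\|_{L^q(\mathcal K)}\le C\big(\|u\|_{L^q(\mathcal K')}+\|t^{1/2}f\|_{L^q(\mathcal K')}+\|g\|_{L^q(\mathcal K')}\big).
\tag{2.4}
$$

Here $\mathcal K$ is compact and $\mathcal K'$ is a neighbourhood of it in $\{t\ge0\}$.

Write $y=(y',y_d)$. For $0<\theta<1$, let $\mathscr C^{j,\theta}$ be the space with norm $\operatorname{ess\,sup}_{y_d}\|u(\cdot,y_d)\|_{C^{j,\theta}}$. Its elements may jump across $\{y_d=0\}$. The second estimate is a special case of Dong's Schauder theory for laminates [17].

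**Lemma 2.3.** *Let $\mathfrak a\in C^{\theta}$ be uniformly elliptic on a ball. Let $u\in H^1$ have compact support in this ball and solve $\operatorname{div}(\mathfrak a\nabla u)=\operatorname{div}f+g$. Then*

$$
\|u\|_{L^\infty}+\|\nabla_{y'}u\|_{C^\theta}\le C\big(\|f\|_{\mathscr C^{0,\theta}}+\|g\|_{L^\infty}\big).
$$

### 2.3. Fronts and main result

From now on $k\ge1$ is an integer and $0<\alpha<1$.

**Definition 2.4 (Trajectories and fronts).** A *trajectory* is a solution of $\dot x=v(t,x)$ whose graph lies in $\mathcal O$. A weak solution has a *$C^{k,\alpha}$ front* at $(t,x)\in\mathcal O$ if a $C^{k,\alpha}$ hypersurface through $x$ divides a neighbourhood of $x$ into two parts, with $\eta(t)=0$ a.e. in one and $\rho(t)=0$ a.e. in the other.

**Theorem 2.5 (Conservation of regularity).** *Let $(\rho,\eta)$ be any weak solution on $[0,T)$.*

1. *Every $(t_0,x_0)\in\mathcal O$ is the starting point of a unique trajectory defined on all of $[t_0,T)$.*
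2. *Let $x(\cdot)$ be a trajectory on an interval $I$. If $0\in I$, assume that $\sigma_0$ is $C^{k+1}$ near $x(0)$. If the solution has a $C^{k,\alpha}$ front at $(t,x(t))$ for one $t\in I$, then it has one for every $t\in I$.*

**Corollary 2.6 (Global smooth fronts).** *Let $E_0\subset\Omega$ be an open set of class $C^{k,\alpha}$, and let $\sigma_0$ be $C^{k+1}$ and positive near $\partial E_0$. Put $\rho_0=\sigma_0\mathbf 1_{E_0}$ and $\eta_0=\sigma_0\mathbf 1_{\Omega\setminus E_0}$. Then every weak solution has the form*

$$
\rho(t)=\sigma(t)\mathbf 1_{E_t},\qquad \eta(t)=\sigma(t)\mathbf 1_{\Omega\setminus E_t},\qquad 0\le t<T,
$$

*where $E_t$ is of class $C^{k,\alpha}$ and is the image of $E_0$ under an isotopy of $\Omega$. Near the front, $\sigma$ is positive and, for $t>0$, of class $C^1$ in $(t,x)$. The law $V=-\nabla p\cdot n$ holds classically.*

*If $F_1,F_2$ are bounded above, such a solution exists for all times. If $\partial E_0$ is $C^\infty$ and $\sigma_0$ is $C^\infty$ near it, then every $\partial E_t$ is $C^\infty$.*

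**Remark 2.7.**

*1.* The results cover no-flux conditions on a box, by even reflection. Under (H-ii) they cover compactly supported solutions in $\mathbb R^d$, by finite speed of propagation.

*2.* Theorem 2.5 is local. The species may be mixed elsewhere, and the front may have singular points or end on the boundary of the vacuum. No regularity is claimed at such end points, nor for a front newly created by a collision of supports.

*3.* Between two positive times, no regularity of the initial data is needed.

## 3. Proof of the main result

Section 3.1 shows that $w$ is Hölder continuous and constructs the local flow. Section 3.2 proves part 1 of Theorem 2.5. Part 2 is treated for $k=1$ in Section 3.3 and for $k\ge2$ in Section 3.4. The estimates are combined in Section 3.5.

### 3.1. Estimates away from the vacuum

For bounded $\phi$ we interpret $D_t\phi$ as $\partial_t\phi+\operatorname{div}(\phi v)-\phi\operatorname{div}v$.

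**Lemma 3.1 (Regularity of $w$).** *For every $q<\infty$, the functions $\partial_tp$, $D^2p$ and $t^{1/2}\nabla w$ belong to $L^q_{\rm loc}(\mathcal O)$. The field $v$ is locally Hölder continuous in $\mathcal O$, and so is $w$ for $t>0$. For some constant $L$,*

$$
|R|\le L,\qquad |D_tR|\le L(1+|w|),
\tag{3.1}
$$

*and*

$$
\partial_tw=\Delta(aw)+\operatorname{div}\big(2D^2p\,\nabla p+R\nabla p\big)-R\Delta p+D_tR .
\tag{3.2}
$$

*The interior bounds in a unit cylinder depend only on $d,q,\chi,L$ and on upper and lower bounds for $\sigma$ there.*

*Proof.* Locally in $\mathcal O$, equation (2.1) is uniformly parabolic with a bounded source. The assertions on $p$ and $v$ follow from [29].

Dividing the equation for $\rho$ by $\sigma$ gives $D_tr=r(1-r)(F_1-F_2)$. The rate $R$ is a smooth function of $(\sigma,r)$ and $v$ is a Sobolev field. The chain rule of DiPerna and Lions [16], together with (2.2), gives (3.1).

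To obtain (3.2), take the Laplacian of $\partial_tp=aw+|\nabla p|^2$ and add the identity

$$
\partial_tR=\operatorname{div}(R\nabla p)-R\Delta p+D_tR .
$$

Since $a$ is locally Lipschitz in $x$, (3.2) has the form (2.3) with $\mathfrak a=a\,\mathrm{Id}$ and $w,f,g\in L^q_{\rm loc}(\mathcal O)$. Mollify it in $x$. By Friedrichs' lemma, the commutator $(a\nabla w)_\varepsilon-a\nabla w_\varepsilon$ is bounded in $L^q_{\rm loc}$. Lemma 2.2 and (2.4) thus apply uniformly in $\varepsilon$ and give the assertions on $w$. ∎

Taking $q$ large, we obtain locally in $\mathcal O$

$$
\|w(t)\|_{C^\theta}\le m(t)\qquad\text{for each }\theta<1 .
\tag{3.3}
$$

Thus $v$ is a bounded gradient with $|\operatorname{div}v|\le m$. Consequently, for nearby points,

$$
|v(t,x)-v(t,y)|\le m(t)\,|x-y|\log\frac1{|x-y|}.
\tag{3.4}
$$

By Osgood's criterion, trajectories exist locally and are unique in both time directions. Given a trajectory on a compact interval $I$ and a time $t_*\in I$, the flow $X_t$ from time $t_*$ to time $t\in I$ is defined near $x(t_*)$. It is a homeomorphism onto a neighbourhood of $x(t)$, and it changes Lebesgue measure by a bounded factor.

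The densities solve linear continuity equations with bounded growth rates. By [16], $\rho(t)\circ X_t$ equals $\rho(t_*)$ times a positive function, and likewise for $\eta$. Hence *the sets $\{r=0\}$ and $\{r=1\}$ are transported by the flow*, up to null sets.

### 3.2. Estimates near the vacuum

Under (H-i), part 1 of Theorem 2.5 is now clear. In this subsection we assume (H-ii), so that $a=\gamma p$. All integrals are taken over $\{p>0\}$. Put $Z=|\nabla p|^2/p$ and fix $\nu$ with

$$
\max\Big\{1,\ \frac12+\frac1\gamma\Big\}<\nu<1+\frac1\gamma .
$$

**Lemma 3.2.** *For every $\tau>0$,*

$$
\int_\tau^T\!\!\int p^\nu\big(|D^2p|^2+Z^2\big)\,dx\,dt<\infty .
$$

*Proof.* Approximate $R$ by smooth, uniformly bounded functions, and $\sigma_0$ by smooth positive data. The corresponding solutions of (2.1) are smooth and positive, and they converge to $\sigma$ locally uniformly for $t>0$. By lower semicontinuity, it suffices to prove a uniform bound for them.

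Let $b=\nu-1\in(0,1/\gamma)$. From $\partial_tp=\gamma p(\Delta p+Z/\gamma+R)$ we get

$$
\frac12\frac{d}{dt}\int p^b|\nabla p|^2=-\gamma\int p^\nu\Big(\Delta p+\frac b2Z\Big)\Big(\Delta p+\frac Z\gamma+R\Big).
$$

Integrate the divergences of $p^\nu(\Delta p\,\nabla p-D^2p\,\nabla p)$ and of $p^b|\nabla p|^2\nabla p$, and eliminate the term $D^2p\,\nabla p\cdot\nabla p$. This gives

$$
\int p^\nu Z\Delta p=\frac2{3\nu}\int p^\nu\big(|D^2p|^2-(\Delta p)^2\big)-\frac b3\int p^\nu Z^2 .
$$

With $\vartheta=(b+2/\gamma)/(3\nu)\in(0,1)$, it follows that

$$
\int p^\nu\Big(\Delta p+\frac b2Z\Big)\Big(\Delta p+\frac Z\gamma\Big)=\int p^\nu\Big[(1-\vartheta)(\Delta p)^2+\vartheta|D^2p|^2+\frac b6\Big(\frac1\gamma-b\Big)Z^2\Big].
$$

All three coefficients are positive. Set $\mathcal E=\int p^\nu Z$ and $\mathcal D=\int p^\nu(|D^2p|^2+Z^2)$. By Young's inequality $\mathcal E'+c\mathcal D\le C$, and by Cauchy–Schwarz $\mathcal E^2\le C\mathcal D$. Hence $\mathcal E(\tau)\le C(1+1/\tau)$, and integration over $(\tau,T)$ gives the claim. ∎

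**Lemma 3.3 (Exponential integrability).** *There is $\lambda_0>0$ such that, for every $\tau>0$,*

$$
\sup_{\tau<t<T}\int p^\nu e^{-\lambda_0(t-\tau)w}\,dx<\infty .
$$

*Proof.* Using $\Delta p=w-R$, we rewrite (3.2) as

$$
\partial_tw=\gamma\operatorname{div}(p\nabla w)+(\gamma+2)\nabla p\cdot\nabla w+\gamma w\Delta p+2|D^2p|^2-\operatorname{div}(R\nabla p)+R\Delta p+D_tR .
$$

Let $\Psi(s)=e^{-s}$ for $s\ge-N$, continued linearly as a $C^1$ function. Put $\lambda=\lambda_0(t-\tau)$ and $\Phi=\Psi(\lambda w)$. With primes denoting derivatives in $w$,

$$
0\le-\Phi'\le\lambda\Phi,\qquad 0\le\Phi''\le\lambda^2\Phi .
$$

Let $\mu=p^\nu\zeta(p/\delta)$, where $\zeta$ is smooth and nondecreasing, vanishes on $[0,1]$ and equals $1$ on $[2,\infty)$. By Lemma 3.1 we may test the equation with $\mu\Phi'$. Integrating the terms containing $\nabla p\cdot\nabla\Phi$ by parts, we find

$$
\begin{aligned}
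\frac d{dt}\int\mu\Phi=\int\mu\Big[&\,\Phi\,(c_1\Delta p-c_2Z+\gamma\nu R)-\gamma p\,\Phi''|\nabla w|^2+R\,\Phi''\nabla w\cdot\nabla p+\nu R\,\Phi'Z\\
&+\Phi'\big(\gamma w\Delta p+2|D^2p|^2+R\Delta p+D_tR\big)+\lambda_0w\,\Psi'(\lambda w)\Big]+e_\delta ,
\end{aligned}
$$

where $c_1=2\gamma\nu-\gamma-2>0$ and $c_2=\nu(\gamma+1-\gamma\nu)>0$. The error $e_\delta$ collects the terms with derivatives of $\zeta$. Since $\Phi$ grows at most linearly,

$$
|e_\delta|\le C_N\int_{\{\delta\le p\le2\delta\}}p^\nu(1+|w|)(1+|\Delta p|+Z).
$$

By Lemma 3.2, $e_\delta\to0$ in $L^1(\tau,T)$ as $\delta\to0$.

We estimate the remaining terms uniformly in $N$. By Young's inequality,

$$
-\gamma p\,\Phi''|\nabla w|^2+R\,\Phi''\nabla w\cdot\nabla p+\nu R\,\Phi'Z\le\Big(\frac{L^2\lambda^2}{4\gamma}+\nu L\lambda\Big)\Phi Z\le c_2\Phi Z,
$$

provided $\lambda_0T$ is small. Since $\Phi\le1$ where $w\ge0$, we have $\Phi\Delta p\le|w|+L\Phi$. By (3.1), the second line of the integrand is at most

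$$
C\Phi+\lambda_0|w|\,|\Psi'(\lambda w)|\Big(1-\frac\gamma2(t-\tau)|w|\Big)\le C\Phi+\lambda_0e^{2\lambda_0/\gamma}|w| .
$$

Therefore

$$
\frac d{dt}\int\mu\Phi\le C\int\mu\Phi+C\int p^\nu|w|+e_\delta .
$$

The middle term is integrable in time by Lemma 3.2, and $\Phi=1$ at $t=\tau$. We apply Gronwall's lemma, let $\delta\to0$, and then let $N\to\infty$. ∎

**Proposition 3.4.** *For every $\tau>0$ there is $C$ such that $w\ge-C(1+|\log p|)$ in $\mathcal O\cap\{t\ge2\tau\}$.*

*Proof.* Let $t_0\ge2\tau$ and $p_0=p(t_0,x_0)>0$. Put $\varrho=cp_0^N$ and $\varepsilon=\varrho^2/p_0$. As $p$ is bounded and Hölder continuous on $[\tau,T)\times\Omega$, we can choose $N$ large and $c$ small, independently of the point, so that $\varepsilon\le\min\{1,\tau\}$ and

$$
\tilde p(s,y):=p_0^{-1}p(t_0+\varepsilon s,\,x_0+\varrho y)\in[\tfrac12,2]\quad\text{on }Q_1 .
$$

The rescaled pressure solves the same equation with $\tilde R=\varepsilon R$ and $\tilde w=\varepsilon w$, and (3.1) holds with the same $L$. By Lemma 3.1, $\tilde w(0,\cdot)$ is bounded in $C^{1/2}(B_{1/2})$ by a fixed constant.

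Hence $|w(t_0,x)-w(t_0,x_0)|\le1$ for $|x-x_0|\le c\varrho\varepsilon^2$, and Lemma 3.3 gives

$$
p_0^\nu\,(\varrho\varepsilon^2)^d\,e^{-\lambda_0(t_0-\tau)w(t_0,x_0)}\le C .
$$

Taking logarithms proves the claim. ∎

For $t>0$ the pressure is $C^1$ in $\mathcal O$, because $\partial_tp=aw+|\nabla p|^2$ is continuous. Along a trajectory, for $t\ge2\tau$,

$$
\frac d{dt}\log p=\gamma w\ge-C(1+|\log p|).
$$

Thus $p$ stays bounded away from zero along it. This proves part 1 of Theorem 2.5.

### 3.3. Estimates for the front

We call the solution *$\alpha$-flat* at $(t,x)$, with constant $C_0$, if there is a half-space $H$ with $x\in\partial H$ and

$$
\int_{B_s(x)}|r(t)-\mathbf 1_H|\le C_0\,s^{d+\alpha}\qquad\text{for }0<s\le1/C_0 .
$$

**Proposition 3.5 (Pointwise conservation of flatness).** *Let $x(\cdot)$ be a trajectory on a compact interval $I$, and suppose that $r=\mathbf 1_{E_t}$ near its graph. If the solution is $\alpha$-flat at $(t_*,x(t_*))$ with constant $C_0$, then it is $\alpha$-flat at $(t,x(t))$ for all $t\in I$. For given $C_0$, the resulting constant is uniform in $t$ and over all trajectories close to $x(\cdot)$.*

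*Proof.* Fix $\alpha<\alpha'<\theta<1$. We only use that $v$ is a bounded gradient, that $D_t\mathbf 1_{E}=0$, and that

$$
\operatorname{div}v=J\mathbf 1_{E_t}+g,\qquad \|J(t)\|_{C^\theta}\le C,\quad\|g(t)\|_{C^\theta}\le m(t).
\tag{3.5}
$$

This holds with $J=F_1(\sigma,0)-F_2(0,\sigma)$ and $g=F_2(0,\sigma)-w$, by (3.3). After a dilation, we may assume these properties for $|x-x(t)|\le5$.

Let $K(y)=y/(|\mathbb S^{d-1}|\,|y|^d)$, so that $\operatorname{div}K=\delta_0$. Let $\zeta$ be a cut-off supported in $B_4$ and equal to $1$ on $B_3$. We fix a small scale $s>0$. All constants below are independent of $s$, and $\langle\cdot\rangle_B$ denotes the mean over $B$.

**Step 1. A moving half-space.** We define a centre $\xi(t)$ and a unit vector $n(t)$ by

$$
\dot\xi=\langle v\rangle_{B_s(\xi)}+c_d\,s\,j\,n,\qquad \dot n=-An+(n\cdot An)\,n,
\tag{3.6}
$$

where

$$
A=\langle\nabla v\rangle_{B_s(\xi)},\qquad j=J(t,\xi),\qquad c_d=\langle\max(y_1,0)\rangle_{B_1}.
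$$

At time $t_*$ we take $\xi=x(t_*)$ and let $n$ be the outer normal of the given half-space. The right-hand sides are bounded and continuous in $(\xi,n)$, so a solution exists locally. By (3.4) and Osgood's lemma, $\xi-x\to0$ uniformly as $s\to0$. For small $s$ the solution therefore exists on $I$ and satisfies $|\xi-x|\le1$.

In the variable $y=x-\xi(t)$, set

$$
H=\{n\cdot y<0\},\qquad \Pi=\partial H,\qquad f=\mathbf 1_{E_t}(\xi+y)-\mathbf 1_H,\qquad u=v(t,\xi+y)-\dot\xi .
$$

We have $|f|=\mathbf 1_E+\mathbf 1_H-2\cdot\mathbf 1_E\mathbf 1_H$, and $\mathbf 1_E$ is transported by $u$. Since $A$ is symmetric, $\dot n\cdot y=-n\cdot Ay$ on $\Pi$. Approximate $\mathbf 1_H$ by smooth monotone functions of $n\cdot y$, and use that $u$ is continuous in $y$. For every Lipschitz $\varphi\ge0$ supported in $B_2$, this gives

$$
\Big|\frac d{dt}\int|f|\varphi\Big|\le\int|f|\,|\operatorname{div}(\varphi u)|+\int_\Pi|n\cdot(u-Ay)|\,\varphi\,dS .
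\tag{3.7}
$$

**Step 2. Decomposition of the velocity.** Write

$$
v(t,\xi+y)=j\,n\min(n\cdot y,0)+j\,K*(\zeta f)(y)+\tilde u(y).
\tag{3.8}
$$

The remainder $\tilde u$ is a bounded gradient, and $\operatorname{div}\tilde u=g(t,\xi)+O(m|y|^\theta)$ in $B_3$. By the pointwise Schauder estimate for the Laplacian, in $B_2$ it equals an affine map with coefficients $O(m)$, up to an error $O(m|y|^{1+\theta})$.

Put

$$
\Lambda=m+\int\zeta|f|\,(s+|z|)^{-d}\,dz .
$$

Splitting the convolution in (3.8) at $|z|=2(s+|y|)$ gives $|v(t,\xi+y)-v(t,\xi)|\le C\Lambda(s+|y|)$. With (3.6), this yields

$$
|u(y)|\le C\Lambda\,(s+|y|)\qquad\text{in }B_2 .
\tag{3.9}
$$

Next let $P\phi(y)=\langle\phi\rangle_{B_s}+\langle\nabla\phi\rangle_{B_s}\,y$. This operator fixes affine maps, and the divergence theorem gives $|P\phi(y)|\le C(1+|y|/s)\sup_{B_s}|\phi|$. By (3.6),

$$
u-Ay=(1-P)\,v(t,\xi+\cdot)-c_d\,s\,j\,n .
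$$

On $\Pi$, applying $1-P$ to the first term of (3.8) gives exactly $c_dsjn$. This cancellation is the purpose of the correction in (3.6). Hence, for $y\in\Pi\cap B_2$,

$$
u-Ay=j\int k(y,z)\,\zeta(z)f(z)\,dz+O\big(m(s+|y|)^{1+\theta}\big),
\tag{3.10}
$$

where

$$
k(y,z)=K(y-z)-K_s(-z)-\nabla K_s(-z)\,y,\qquad K_s(z)=\frac{z}{|\mathbb S^{d-1}|\max(|z|,s)^d}.
$$

**Step 3. The kernel estimate.** For $0<b<1$ let $\psi_b(y)=(s+|y|)^{-d-b}$. We claim that

$$
\int_\Pi|n\cdot k(y,z)|\,\psi_b(y)\,dS(y)\le C_b\,\psi_b(z)\qquad\text{for a.e. }z .
\tag{3.11}
$$

Put $\ell=s+|z|$. On the part of $\Pi$ where $s+|y|\ge\ell/4$, we treat the three terms of $k$ separately. There $\psi_b(y)\le C\psi_b(z)$. The function $|n\cdot K(y-z)|$ is half the Poisson kernel, so

$$
\int_\Pi|n\cdot K(y-z)|\,dS(y)=\frac12\qquad\text{for }z\notin\Pi .
$$

The other two terms contribute at most $C\ell^{1-d}\ell^{-1-b}$ and $C\ell^{-d}\ell^{-b}$, because $b>0$.

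On the rest of $\Pi$, both $s$ and $|y|$ are smaller than $|z|/3$. Then $K_s=K$ near $-z$, and Taylor's formula gives $|k|\le C|y|^2\ell^{-d-1}$. Since $b<1$, this part contributes at most $C\ell^{-d-1}\ell^{1-b}$. This proves (3.11).

**Step 4. Gronwall's lemma.** For $0<b<\theta$ define

$$
M_b(t)=e+\int|f|\,\zeta(2y)\,\psi_b(y)\,dy .
$$

We use (3.7) with $\varphi=\zeta(2y)\psi_b$. The first term on its right-hand side is at most $C\Lambda M_b$, by (3.9) and the bound $(s+|y|)|\nabla\psi_b|\le C\psi_b$. The second is at most $CM_b+Cm$, by (3.10), (3.11) and $b<\theta$. Splitting the integral in $\Lambda$ at $s+|z|=M_b^{-1/b}$, we arrive at

$$
|M_b'|\le C\Lambda M_b,\qquad \Lambda\le C(m+\log M_b).
\tag{3.12}
$$

Flatness at $t_*$ gives $M_{\alpha/2}(t_*)\le C$ and $M_{\alpha'}(t_*)\le Cs^{\alpha-\alpha'}$. With $b=\alpha/2$, (3.12) is a linear differential inequality for $\log M_b$, and it yields $\int_I\Lambda\,dt\le C$. With $b=\alpha'$, it then yields

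$$
M_{\alpha'}(t)\le Cs^{\alpha-\alpha'}\qquad\text{for all }t\in I .
$$

Moreover, $y=x-\xi$ solves $\dot y=u(y)$ and vanishes at $t_*$. Thus (3.9) gives $|x(t)-\xi(t)|\le C_1s$.

**Step 5. Varying the scale.** Fix $t$. Let $H_s=\xi(t)+H$ be the half-space obtained at scale $s$, and put $N=2C_1+2$. We have shown that $\partial H_s$ meets $\overline{B}_{C_1s}(x(t))$ and that

$$
\int_{B_{Ns}(x(t))}|\mathbf 1_{E_t}-\mathbf 1_{H_s}|\le Cs^{d+\alpha}.
$$

Hence $H_s$ and $H_{2s}$ differ in this ball by a set of measure at most $Cs^{d+\alpha}$. Their normals therefore differ by at most $Cs^\alpha$, and their signed distances from $x(t)$ by at most $Cs^{1+\alpha}$. Summing over dyadic scales gives a limiting half-space, with $x(t)$ on its boundary, that satisfies the same estimate. ∎

**Proposition 3.6 ($C^{1,\alpha}$ fronts).** *Part 2 of Theorem 2.5 holds for $k=1$, and the front is transported by the flow.*

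*Moreover, each time in $I$ lies in a relatively open interval $I'\subset[0,T)$, to which the trajectory extends, with the following property. Near the trajectory over $I'$, and in a fixed orthonormal frame, $r=\mathbf 1_{\{x_d<h(t,x')\}}$. Here $h\in C^1$, $h(t,\cdot)$ is bounded in $C^{1,\alpha}$, and*

$$
\partial_th=v_d-v'\cdot\nabla h\qquad\text{on the front}.
\tag{3.13}
$$

*Proof.* We may assume that $I$ is compact. Since $\mathcal O$ is relatively open, we may also extend the trajectory slightly. Let $\Gamma_t$ and $E_t$ be the images under $X_t$ of the front at time $t_*$ and of the side occupied by $\rho$. Near $x(t)$ we have $r=\mathbf 1_{E_t}$, and $\Gamma_t$ is a relatively closed topological hypersurface.

By Proposition 3.5, the solution is uniformly $\alpha$-flat at all points $y\in\Gamma_t$ near $x(t)$. Let $n_y$ be the corresponding normals. Comparing the half-spaces at $y$ and $z$ in $B_{2|y-z|}(y)$ gives

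$$
|n_y-n_z|\le C|y-z|^\alpha,\qquad|n_y\cdot(y-z)|\le C|y-z|^{1+\alpha}.
$$

Consider a small cylinder of fixed size, centred at $x(t)$, with axis $n_{x(t)}$. By these inequalities, all chords of $\Gamma_t$ in it have slope at most $1/2$. The projection of $\Gamma_t$ to the base is therefore injective and has relatively closed image. The image is open by invariance of domain. So $\Gamma_t$ is a graph over the whole base, and the inequalities bound this graph in $C^{1,\alpha}$. On each side $r$ is constant, and by flatness the two values differ.

The surfaces $\Gamma_t$ move continuously and are uniformly $C^{1,\alpha}$, so their normals are continuous in time. One frame thus serves on a short interval. Differentiating the identity $x_d=h(t,x')$ along trajectories on the front gives (3.13), whose right-hand side is continuous. ∎

### 3.4. Estimates for higher derivatives

Let $k\ge2$ and fix $1>\theta_1>\dots>\theta_k=\alpha$. We work on an interval $I'$ as in Proposition 3.6, and we assume that the front is $C^{k,\alpha}$ at $(t_*,x(t_*))$ for some $t_*\in I'$. If $0\in I'$, we assume that $\sigma_0$ is $C^{k+1}$ near $x(0)$. All function spaces are local, in a neighbourhood of the trajectory over $I'$ that may shrink at each step.

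We prove by induction on $j\le k$ that

$$
h\in L^\infty_tC^{j,\theta_j},\qquad\partial_th\in L^q_tC^{j-1,\theta_j}\quad\text{for all }q<\infty .
\tag{$A_j$}
$$

Proposition 3.6, applied with exponent $\theta_1$, and Lemma 3.1 give $(A_1)$. The inductive step has a parabolic part, which gains almost one tangential derivative for $w$, and an elliptic part, which works in both time directions.

We flatten the front by $y=(x',x_d-h(t,x'))$. This map has Jacobian matrix $B=\mathrm{Id}-e_d\otimes\nabla h$, of determinant $1$. It transforms $\partial_tu-\operatorname{div}(a\nabla u)=\operatorname{div}f+g$ into

$$
\partial_tu-\operatorname{div}\big(aBB^{T}\nabla u\big)=\operatorname{div}\big(Bf+u\,\partial_th\,e_d\big)+g .
\tag{3.14}
$$

Let $\partial^i$ denote any derivative of order $i$ in $y'$, and let $\tau_\ell$ be translation by a small vector $\ell\in\mathbb R^{d-1}$. A *quotient of order $i+\theta$*, where $0<\theta\le1$, is an operator

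$$
D=|\ell|^{-\theta}(\tau_\ell-1)\,\partial^i .
$$

We write $u\in\mathcal T^s$ if $u$ and all its quotients of order at most $s$ are bounded in $L^q_{t,y}$, uniformly in $\ell$, for every $q<\infty$. By Leibniz' rule and Hölder's inequality, $\mathcal T^s$ is an algebra, and smooth functions of its bounded elements belong to it. It also contains $\mathbf 1_{\{y_d<0\}}$.

**Lemma 3.7 (Tangential regularity).**

1. *Let $u$ solve (2.3) with $\mathfrak a$ continuous and elliptic. Suppose that $\mathfrak a,u,f,g\in\mathcal T^s$ and that $\nabla u\in L^2_{\rm loc}$ for $t>0$. Then $t^{1/2}\nabla u\in\mathcal T^s$.*
2. *If $0\in I'$, suppose in addition that $\nabla u\in\mathcal T^0$, and that $u(0)$ and its quotients of order at most $s$ are bounded in every $W^{1,q}$. Then $\nabla u\in\mathcal T^s$.*
3. *For any function $u$, if $u,\nabla u\in\mathcal T^{i+\theta}$ with $0<\theta<1$, then $u\in L^q_t\mathscr C^{i+1,\theta'}$ for all $0<\theta'<\theta$ and $q<\infty$.*

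*Proof.* For $s=0$, parts 1 and 2 are (2.4) and Lemma 2.2. Suppose they hold at the integer order $i$, and let $D$ have order $i+\theta\le s$. Then $Du$ solves (2.3) with $Dg$ in place of $g$, and with

$$
Df+\big(D(\mathfrak a\nabla u)-\mathfrak aD\nabla u\big)
$$

in place of $f$. The bracket is a sum of products in which $\mathfrak a$ is differentiated to order at most $s$ and $\nabla u$ to order at most $i$. It is therefore bounded in every $L^q$, after multiplication by $t^{1/2}$ in part 1. The same linear estimates now bound $t^{1/2}\nabla Du$, respectively $\nabla Du$.

For part 3, Morrey's inequality bounds the quotients of order $i+\theta$ in $L^q_tC^{1-d/q}$. Hence

$$
\|(\tau_\ell-1)^2\partial^iu\|_{L^q_tL^\infty_y}\le C|\ell|^{1+\theta-d/q}.
$$

Take $q$ so large that $\theta'<\theta-d/q$ and integrate in $\ell$. This gives $\partial^iu\in L^q_tL^\infty_{y_d}B^{1+\theta'}_{\infty,q}$, and $B^{1+\theta'}_{\infty,q}\subset C^{1,\theta'}$. ∎

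**Lemma 3.8 (Parabolic step).** *Assume $(A_j)$ with $j<k$, and put $\theta=\theta_{j+1}$. In the variables $y$,*

$$
v\in L^q_t\mathscr C^{j,\theta}\ \text{ for all }q<\infty,\qquad \operatorname{div}_xv\in L^1_t\mathscr C^{j,\theta}.
$$

*Proof.* Let $s=j-1+\theta_j$, so that $B,\partial_th\in\mathcal T^s$. In the variables $x$, the derivatives $\sigma_l=\partial_{x_l}\sigma$ solve

$$
\partial_t\sigma_l-\operatorname{div}(a\nabla\sigma_l)=\operatorname{div}\big(\beta''(\sigma)\,\sigma_l\nabla\sigma+\sigma R\,e_l\big).
$$

They are bounded, and $\nabla\sigma_l\in\mathcal T^0$ by Lemma 3.1. On each side of the front, $R$ is a smooth function of $\sigma$.

Suppose that all $\nabla\sigma_l$ belong to $\mathcal T^i$ for an integer $i<s$, and let $s'=\min(i+1,s)$. Then $\sigma$ and all $\sigma_l$ belong to $\mathcal T^{s'}$. So do the coefficients and data of the transformed equation (3.14). If $0\in I'$, the initial values have the regularity required in Lemma 3.7, since $\sigma_0\in C^{j+2}$ and $h(0)\in C^{j,\theta_j}$. That lemma gives $\nabla\sigma_l\in\mathcal T^{s'}$. After finitely many steps, $\nabla\sigma_l\in\mathcal T^s$.

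It follows that $\nabla_xp$, $D_x^2p$, $R$ and $w$ belong to $\mathcal T^s$. So does $D_tR$, which on each side is $w$ times a smooth function of $\sigma$. We transform (3.2) by (3.14) and apply part 1 of Lemma 3.7 to get $t^{1/2}\nabla w\in\mathcal T^s$.

Finally, we apply part 3 of Lemma 3.7 to $v$, $F_1(\sigma,0)$, $F_2(0,\sigma)$ and $t^{1/2}w$. The claim follows because $\operatorname{div}_xv=R-w$ and $t^{-1/2}\in L^{q/(q-1)}$ for $q>2$. ∎

**Lemma 3.9 (Elliptic step).** *For $j<k$, $(A_j)$ implies $(A_{j+1})$.*

*Proof.* Put $\theta=\theta_{j+1}$ and work on a compact subinterval of $I'$ containing $t_*$. We parametrise the front by particles:

$$
\Gamma(t,y')=X_t\big(y',h(t_*,y')\big)=\big(\phi(t,y'),\,h(t,\phi(t,y'))\big).
$$

Here $\phi$ is the flow of the trace of $v'$ on the front. By Lemma 3.8 this trace lies in $L^1_tC^{j,\theta}$. Thus the maps $\phi(t,\cdot)$ are uniformly $C^{j,\theta}$ diffeomorphisms, and $\Gamma\in L^\infty_tC^{j,\theta}$.

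Let

$$
Y(t,y)=\Gamma(t,y')+y_de_d,\qquad U=v\circ Y,\qquad G=(\operatorname{div}v)\circ Y .
$$

These coordinates differ from the previous ones only by the tangential map $\phi$, so $U,G\in L^1_t\mathscr C^{j,\theta}$. The symmetric matrix $\nabla v$ is determined by its trace and its action on the $d-1$ tangent vectors. Hence the full gradient satisfies $\nabla U\in L^1_t\mathscr C^{j-1,\theta}$.

The identity $\Delta v_l=\partial_l\operatorname{div}v$ and the law of motion become

$$
\operatorname{div}S_l=0,\quad S_l:=\mathfrak a\nabla U_l-G\,\mathfrak b_l,\qquad\qquad\partial_t\Gamma=U|_{y_d=0}.
$$

The coefficients $\mathfrak a=\det(\nabla Y)(\nabla Y)^{-1}(\nabla Y)^{-T}$ and $\mathfrak b_l=\det(\nabla Y)(\nabla Y)^{-1}e_l$ are smooth functions of $\nabla\Gamma$.

Take $D=|\ell|^{-1}(\tau_\ell-1)\partial^{j-1}$ and a cut-off $\zeta=\zeta_1(y')\zeta_2(y_d)$ with small support. We require $\zeta_1=1$ near $x'(t_*)$ and $\zeta_2=1$ near $0$. The quantity

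$$
N(t)=\|\zeta_1D\Gamma(t)\|_{C^{1,\theta}}
$$

is bounded for each fixed $\ell$. By the chain rule, $\|\zeta D\mathfrak a\|_{C^\theta}+\|\zeta D\mathfrak b_l\|_{C^\theta}\le C(1+N)$.

Expand $\zeta DS_l$ by Leibniz' rule. Apart from $\zeta\mathfrak a\nabla DU_l$ and the terms containing $D\mathfrak a$ or $D\mathfrak b_l$, every term differentiates $\mathfrak a$, $\mathfrak b_l$ and $\nabla U$ at most $j-1$ times, and $G$ at most $j$ times. Therefore

$$
\zeta DS_l=\mathfrak a\nabla(\zeta DU_l)-f,\qquad\|f\|_{\mathscr C^{0,\theta}}\le m\,(1+N),
$$

with $m$ independent of $\ell$.

We also have $\operatorname{div}(\zeta DS_l)=\nabla\zeta\cdot DS_l$. Now $DS_l$ is the derivative, in the direction $\ell/|\ell|$, of $\int_0^1\tau_{\kappa\ell}\,\partial^{j-1}S_l\,d\kappa$, whose $\mathscr C^{0,\theta}$ norm is at most $m$. Hence

$$
\nabla\zeta\cdot DS_l=\operatorname{div}f_1+g_1,\qquad \|f_1\|_{\mathscr C^{0,\theta}}+\|g_1\|_{L^\infty}\le m .
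$$

Lemma 2.3, applied to $\zeta DU_l$ and restricted to $y_d=0$, gives

$$
\|\partial_t(\zeta_1D\Gamma)\|_{C^{1,\theta}}\le m\,(1+N).
$$

Since $h(t_*)\in C^{k,\alpha}\subset C^{j+1,\theta}$, the value $N(t_*)$ is bounded uniformly in $\ell$. By Gronwall's lemma, so is $N(t)$, on both sides of $t_*$.

Letting $\ell\to0$ gives $\Gamma\in L^\infty_tC^{j+1,\theta}$. The same then holds for $h=\Gamma_d\circ\phi^{-1}$. The bound on $\partial_th$ follows from (3.13) and Lemma 3.8. ∎

### 3.5. Conclusion of the proof

*Proof of Theorem 2.5.* Part 1 was proved in Section 3.2, and part 2 for $k=1$ in Proposition 3.6.

Let $k\ge2$. By Proposition 3.6, $I$ is covered by intervals $I'$, which we may choose to avoid $0$ if $0\notin I$. If the front is $C^{k,\alpha}$ at one time of such an interval, then $(A_k)$ shows that it is so at all times of that interval. The set of these times is thus open, closed and nonempty in $I$. ∎

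*Proof of Corollary 2.6.* On a compact time interval, the trajectories starting on $\partial E_0$ fill a compact subset of $\mathcal O$. Cut off $v$ outside a neighbourhood of this set. The resulting flow is an isotopy of $\Omega$, and we let $E_t$ be the image of $E_0$.

Near $\partial E_t$ we have $r=\mathbf 1_{E_t}$. Theorem 2.5 and Proposition 3.6 give the regularity of $\partial E_t$ and its law of motion, while Lemma 3.1 gives the regularity of $\sigma$. The $C^\infty$ statement follows because $k$ is arbitrary.

Take a smooth $\varphi(t,x)\ge0$ that vanishes on $\overline{E_t}$ and equals $1$ outside a thin neighbourhood of $\overline{E_t}$. Then $\rho=0$ wherever $\varphi$ is not locally constant, so

$$
\frac d{dt}\int\rho\varphi\le C\int\rho\varphi .
$$

Hence $\rho=0$ outside $E_t$. In the same way $\eta=0$ in $E_t$.

Existence follows from the energy argument of [30, 24], which we recall. Replace the growth rates by $f_1(\sigma)=F_1(\sigma,0)$ and $f_2(\sigma)=F_2(0,\sigma)$. Add $\varepsilon\Delta\rho$ and $\varepsilon\Delta\eta$ to the equations, and approximate the data by smooth positive functions. The sum then solves a uniformly parabolic scalar equation with bounded source, and each species solves a linear parabolic equation. Classical solutions therefore exist globally, and they are uniformly bounded on bounded time intervals.

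Testing the equation for $\sigma_\varepsilon$ with $\beta(\sigma_\varepsilon)$ gives, with $\mathcal B'=\beta$,

$$
\int\mathcal B(\sigma_\varepsilon(T))+\int_0^T\!\!\int|\nabla\beta(\sigma_\varepsilon)|^2\le\int\mathcal B(\sigma_\varepsilon(0))+\int_0^T\!\!\int(\rho_\varepsilon f_1+\eta_\varepsilon f_2)\,\beta(\sigma_\varepsilon).
$$

Along a subsequence, $\sigma_\varepsilon$ converges a.e. by the usual compactness for the scalar equation, and $\rho_\varepsilon,\eta_\varepsilon,r_\varepsilon$ converge weakly-$*$. Testing the limiting scalar equation with $\beta(\sigma)$ gives the same relation with equality. Hence $\nabla\beta(\sigma_\varepsilon)$ converges strongly in $L^2$, and all terms pass to the limit.

By the first part of the proof, the limit is segregated. It therefore solves (1.1) with the original rates. ∎

## 4. An example: loss of bounded variation

In one dimension the total variation of the densities stays bounded on finite time intervals [10]. We show that this fails in the plane as soon as the two growth rates differ. The result applies, for example, to the rates $F_1=1-\sigma$ and $F_2=1-\sigma/2$ simulated in [10]. The mechanism is the accumulation of strain over many scales, known from the Euler equations [27, 7, 18].

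**Theorem 4.1 (Instantaneous loss of $BV$).** *Let $d=2$, and suppose that $F_1(\bar\sigma,0)\ne F_2(0,\bar\sigma)$ for some $\bar\sigma>0$. There are segregated data $\rho_0,\eta_0\in BV(\Omega)$ with $\sigma_0\equiv\bar\sigma$ such that every weak solution satisfies $\rho(t),\eta(t)\notin BV(\Omega)$ for all sufficiently small $t>0$.*

*Proof.* By symmetry we may assume $F_1(\bar\sigma,0)<F_2(0,\bar\sigma)$. After a dilation, $\Omega$ contains the disc $B_5\subset\mathbb C$.

**Step 1. The data.** Let

$$
\kappa=\frac{\pi}{24},\qquad s_n=\exp(-2^{n^2}),\qquad N_n=\lceil2^{-n}/s_n\rceil\qquad(n\ge1).
$$

The set $E_0$ is a union of open sectors with vertex $0$. The first is $S=\{0<|x|<1/4,\ -\kappa<\arg x<0\}$. For each $n$ we add $N_n$ sectors of radius $s_n$. We choose all their angular intervals to have disjoint closures in $(0,\kappa)$ and to accumulate only at $\kappa$.

Since $\sum N_ns_n<\infty$, the set $E_0$ has finite perimeter. Put $\rho_0=\bar\sigma\mathbf 1_{E_0}$ and $\eta_0=\bar\sigma-\rho_0$.

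Here $\mathcal O=[0,T)\times\Omega$ and $r(t)=\mathbf 1_{E_t}$ with $E_t=X_t(E_0)$. We measure positions from $X_t(0)$ and restrict to a short interval $[0,t_0]$. On it $E_t\subset B_{1/2}$, and $j=J(t,X_t(0))\le-c$, with $J$ as in (3.5). By (3.5), a particle moves according to

$$
\dot y=j\,\big(K*\mathbf 1_{E_t}(y)-K*\mathbf 1_{E_t}(0)\big)+O(m|y|).
$$

Now $K(z)=1/(2\pi\bar z)$. The region $|z|<2|y|$ contributes $O(|y|)$, and outside it we use Taylor's formula. This gives

$$
\frac{\dot y}{y}=\frac{|j|}{2\pi}\int_{E_t\cap\{|z|>|y|\}}\frac{e^{2i(\arg z-\arg y)}}{|z|^2}\,dz+O(m).
\tag{4.1}
$$

In particular, for $C$ large, $Q_y(t)=e^{C\int_0^tm}\log(1/|y(t)|)$ is nondecreasing. For small $t_0$ it follows that $|y(t)|\le|y(0)|^{1/2}$.

**Step 2. The set stays in a cone.** Put $\kappa(t)=\kappa+C\int_0^tm$, where $C$ dominates the error in (4.1), and assume $\kappa(t_0)\le2\kappa$. We claim that $|\arg y(t)|\le\kappa(t)$ for all particles of $E_0$.

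Fix $N$ and call a particle *active* at time $t$ if $Q_y(t)\le N$. An active particle was active at all earlier times, and the integral in (4.1) for it involves only active particles. Let $D(t)$ be the supremum of $(|\arg y(t')|-\kappa(t'))_+$ over $t'\le t$ and over particles active at time $t'$. It is finite by (4.1).

If $y$ and $z$ are active and $\arg y>\kappa(t)$, then

$$
\sin2(\arg z-\arg y)\le CD(t).
$$

This is trivial when $D\ge\kappa$, and otherwise $\arg z-\arg y\in[-\pi/4,D]$. The case $\arg y<-\kappa(t)$ is symmetric. The imaginary part of (4.1) now gives $D(t)\le CN\int_0^tD$, so $D=0$. Letting $N\to\infty$ proves the claim.

**Step 3. Stretching.** Define

$$
\mathcal I(t,s)=\int_{E_t\cap\{|z|>s\}}|z|^{-2}\,dz,\qquad\mathcal L(t,s)=\int_0^t\mathcal I(t',s)\,dt' .
$$

Inside the cone, $\cos2(\arg z-\arg y)\ge1/2$. The real part of (4.1) therefore gives

$$
c\,\mathcal I(t,|y|)-Cm\le\frac d{dt}\log|y|\le C\,\mathcal I(t,|y|)+Cm .
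\tag{4.2}
$$

The lower bound implies $|y(t)|\ge c_0|y(0)|$. Particles with $|y(0)|>s/c_0$ thus remain outside $B_s$, and they satisfy $|y(t)|\le Ce^{C\mathcal L(t,s)}|y(0)|$. The flow changes areas by a bounded factor. Counting only the particles of $S$, we obtain for small $s$

$$
\partial_t\mathcal L(t,s)\ge c\,e^{-2C\mathcal L(t,s)}\log\frac1s,\qquad\text{hence}\qquad e^{2C\mathcal L(t,s)}\ge c\,t\log\frac1s .
$$

A particle of $E_0$ with $|y(0)|=s$ stays in $\overline B_{\sqrt s}$. The lower bound in (4.2) then gives, for some $\delta>0$,

$$
|y(t)|\ge c\,s\,e^{c\mathcal L(t,\sqrt s)}\ge c\,s\,\Big(t\log\frac1s\Big)^{\delta}.
$$

**Step 4. The perimeter.** Fix $t\in(0,t_0]$ and a large $n$. The image of each sector of radius $s_n$ is connected and has $0$ in its closure. By Step 3 it reaches the distance

$$
\ell_n=c\,s_n\big(t\,2^{n^2}\big)^\delta .
$$

Every circle about $0$ of radius less than $\ell_n$ therefore meets all $N_n$ of these open sets.

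Away from the vertex, each point in the closure of a sector has a neighbourhood that meets no other sector. The homeomorphism $X_t$ preserves this property. So any arc joining two different images contains an open arc outside $E_t$, and the essential variation of $\mathbf 1_{E_t}$ on each such circle is at least $N_n$. Slicing in polar coordinates gives

$$
\operatorname{Per}(E_t)\ge N_n\ell_n\ge c\,2^{-n}\big(t\,2^{n^2}\big)^\delta\longrightarrow\infty\qquad(n\to\infty).
$$

Since $\sigma(t)$ is $C^1$ and positive, neither $\rho(t)$ nor $\eta(t)$ has bounded variation. ∎

## References

1. D. G. Aronson and P. Bénilan, *Régularité des solutions de l'équation des milieux poreux dans $\mathbb R^N$*, C. R. Acad. Sci. Paris 288 (1979).
2. A. L. Bertozzi and P. Constantin, *Global regularity for vortex patches*, Comm. Math. Phys. 152 (1993).
3. A. Bertozzi, J. Garnett, T. Laurent and J. Verdera, *The regularity of the boundary of a multidimensional aggregation patch*, SIAM J. Math. Anal. 48 (2016).
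4. M. Bertsch, R. Dal Passo and M. Mimura, *A free boundary problem arising in a simplified tumour growth model of contact inhibition*, Interfaces Free Bound. 12 (2010).
5. M. Bertsch, M. E. Gurtin, D. Hilhorst and L. A. Peletier, *On interacting populations that disperse to avoid crowding: preservation of segregation*, J. Math. Biol. 23 (1985).
6. M. Bertsch, D. Hilhorst, H. Izuhara and M. Mimura, *A nonlinear parabolic-hyperbolic system for contact inhibition of cell-growth*, Differ. Equ. Appl. 4 (2012).
7. J. Bourgain and D. Li, *Strong ill-posedness of the incompressible Euler equation in borderline Sobolev spaces*, Invent. Math. 201 (2015).
8. J. C. Cantero and M. Magaña, *Persistence of $C^2$ regularity for aggregation patches and a classification for linear transforms of the Newtonian gradient*, arXiv:2611.03258.
9. J. C. Cantero, J. Mateu, J. Orobitg and J. Verdera, *The regularity of the boundary of vortex patches for some non-linear transport equations*, arXiv:2103.05356.
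10. J. A. Carrillo, S. Fagioli, F. Santambrogio and M. Schmidtchen, *Splitting schemes & segregation in reaction-(cross-)diffusion systems*, SIAM J. Math. Anal. 50 (2018); arXiv:1711.05434.
11. J. A. Carrillo, A. Jüngel, J. Skrzeczkowski and Y. Yao, *Non-uniqueness of weak solutions to cross-diffusion systems with advection*, arXiv:2606.25783.
12. J.-Y. Chemin, *Persistance de structures géométriques dans les fluides incompressibles bidimensionnels*, Ann. Sci. École Norm. Sup. 26 (1993).
13. R. Danchin, *Évolution temporelle d'une poche de tourbillon singulière*, Comm. Partial Differential Equations 22 (1997).
14. N. David and B. Perthame, *Free boundary limit of a tumor growth model with nutrient*, J. Math. Pures Appl. 155 (2021).
15. E. DiBenedetto, *Degenerate Parabolic Equations*, Springer, 1993.
16. R. J. DiPerna and P.-L. Lions, *Ordinary differential equations, transport theory and Sobolev spaces*, Invent. Math. 98 (1989).
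17. H. Dong, *Gradient estimates for parabolic and elliptic systems from linear laminates*, Arch. Ration. Mech. Anal. 205 (2012); arXiv:1201.5146.
18. T. M. Elgindi and I.-J. Jeong, *Ill-posedness for the incompressible Euler equations in critical Sobolev spaces*, Ann. PDE 3 (2017).
19. J. Fischer and S. Hensel, *Weak–strong uniqueness for the Navier–Stokes equation for two fluids with surface tension*, Arch. Ration. Mech. Anal. 236 (2020).
20. G. Galiano, S. Shmarev and J. Velasco, *Existence and nonuniqueness of segregated solutions to a class of cross-diffusion systems*, arXiv:1311.3454.
21. M. E. Gurtin and A. C. Pipkin, *A note on interacting populations that disperse to avoid crowding*, Quart. Appl. Math. 42 (1984).
22. P. Gwiazda, B. Perthame and A. Świerczewska-Gwiazda, *A two-species hyperbolic–parabolic model of tissue growth*, Comm. Partial Differential Equations 44 (2019).
23. D. Hoff, *Dynamics of singularity surfaces for compressible, viscous flows in two space dimensions*, Comm. Pure Appl. Math. 55 (2002).
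24. M. Jacobs, *Existence of solutions to reaction cross diffusion systems*, arXiv:2107.12412.
25. M. Jacobs, *Lagrangian solutions to the porous media equation and reaction diffusion systems*, arXiv:2208.01792.
26. I. Kim and J. Tong, *Interface dynamics in a two-phase tumor growth model*, arXiv:2002.03487.
27. A. Kiselev and V. Šverák, *Small scale creation for solutions of the incompressible two-dimensional Euler equation*, Ann. of Math. 180 (2014).
28. N. V. Krylov, *Parabolic and elliptic equations with VMO coefficients*, Comm. Partial Differential Equations 32 (2007).
29. O. A. Ladyzhenskaya, V. A. Solonnikov and N. N. Ural'tseva, *Linear and Quasilinear Equations of Parabolic Type*, AMS, 1968.
30. B. C. Price and X. Xu, *Global existence theorem for a model governing the motion of two cell populations*, Kinet. Relat. Models 13 (2020).
31. J. Skrzeczkowski, *Global solutions to cross-diffusion systems with independent advections in one dimension*, arXiv:2603.20153.
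32. J. L. Vázquez, *The Porous Medium Equation: Mathematical Theory*, Oxford University Press, 2007.
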